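\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\kk}{\mathbf{k}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\x}{\vec{x}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
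\newcommand{\cP}{\mathcal{P}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bmu}{\boldsymbol{\mu}}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\sEnd}{\mathcal{E}nd}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\CM}{\mathsf{CM}}
\DeclareMathOperator{\vect}{\mathsf{vect}}
\DeclareMathOperator{\coh}{\mathsf{coh}}
\DeclareMathOperator{\fd}{\mathsf{fd}}
\DeclareMathOperator{\Filt}{\mathsf{Filt}}

\begin{document}

\title[The Cohen--Macaulay type of normal surface singularities]{Ideal quotients and the Cohen--Macaulay type of normal surface singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture of Drozd, Greuel and Kashuba that a normal surface singularity which is not log canonical is Cohen--Macaulay wild. More precisely, we realize the category of finite dimensional modules over the free algebra on two generators as an ideal quotient of a full subcategory of Cohen--Macaulay modules. For a log canonical singularity, we embed an ideal quotient of the whole category of Cohen--Macaulay modules into the category of vector bundles on a weighted nodal curve. These results determine the Cohen--Macaulay type of every normal surface singularity over an algebraically closed field of any characteristic. The type is finite for log terminal singularities, tame for the other log canonical singularities, and wild in all remaining cases.
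\end{abstract}

\maketitle

\section{Introduction}

Ideal quotients are a basic tool for comparing Cohen--Macaulay modules with objects that are easier to describe. Kussin--Lenzing--Meltzer \cite{KLM} obtained invariant subspaces of nilpotent operators from vector bundles on a weighted projective line by factoring out certain line bundles. Chen \cite{C} and Demonet--Iyama \cite{DI} studied the exact structures on such quotients, and Weng \cite{W} carried the construction over to $n$-exact categories and to ACM bundles on Geigle--Lenzing projective planes. The vector bundles on a weighted projective line are the graded Cohen--Macaulay modules over a ring of dimension two. Their representation type is decided by the sign of the degree of the canonical bundle \cite{GL}. A natural question is what decides the type of an arbitrary normal surface singularity, where no grading is available.

In characteristic zero, Herzog \cite{He}, Auslander \cite{Au} and Esnault \cite{Es} showed that the singularities of finite Cohen--Macaulay type are the quotient singularities, that is, the log terminal ones. Kahn \cite{Ka} proved that simple elliptic singularities are tame. Drozd--Greuel--Kashuba \cite{DGK} proved tameness for cusps and for quotients of simple elliptic and cusp singularities, and thus for all remaining log canonical singularities. They showed that the other minimally elliptic singularities are wild, and conjectured that every normal surface singularity which is not log canonical is wild; see also \cite{BD}. Fern\'andez de Bobadilla--Romano-Vel\'azquez \cite{FR} treated complex Gorenstein singularities, with wildness understood as the existence of families of indecomposable modules of unbounded dimension. To our knowledge, the general conjecture has remained open.

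In this paper, we prove the conjecture, with wildness understood in the stronger sense of a representation embedding. We also establish the whole trichotomy in arbitrary characteristic.

Let $\kk$ be an algebraically closed field. A \emph{normal surface singularity} is a complete noetherian normal local $\kk$-algebra $(R,\mm)$ of dimension two with residue field $\kk$. Denote by $\CM R$ the category of maximal Cohen--Macaulay $R$-modules. The three representation types are recalled in Definition~\ref{def types}.

\begin{mainthm}[Theorems~\ref{finite and tame},~\ref{wild} and Remark~\ref{exclusive}]\label{Thm A}
Let $R$ be a normal surface singularity. The following hold.
\begin{itemize}
\item[(a)] $R$ is CM finite if and only if it is log terminal.
\item[(b)] $R$ is CM tame if and only if it is log canonical but not log terminal.
\item[(c)] $R$ is CM wild if and only if it is not log canonical.
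\end{itemize}
\end{mainthm}

In particular, the type depends only on the weighted resolution graph. Part~(c) is the conjecture of \cite{DGK}, and it requires no Gorenstein or $\Q$-Gorenstein hypothesis. In characteristic zero, part~(a) and the `if' part of~(b) are the results recalled above. In positive characteristic, these two parts also cover singularities which are not quotients by groups of order prime to the characteristic; for rational double points, finiteness is due to Artin--Verdier \cite{AV}.

Theorem~\ref{Thm A} is deduced from two ideal quotient theorems. We call an ideal $\mathscr I$ of an additive category \emph{radical} if every morphism which is invertible modulo $\mathscr I$ is invertible. Contracting the dead-end chains in a good resolution of $R$ leaves a nodal curve with weighted points. We call it the \emph{core} of $R$ and denote it by $\cE$; see Sections~\ref{sec: core} and~\ref{sec: root stacks}. The following theorem shows that, in the log canonical case, the core takes the place of the weighted projective line.

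\begin{mainthm}[Theorem~\ref{ideal quotient}]\label{Thm B}
Let $R$ be log canonical and not regular. There are a radical ideal $\mathscr I$ of $\CM R$ and a fully faithful, rank preserving functor
\[
\CM R/\mathscr I\longrightarrow\vect\cE .
\]
If the core has a single component $C$, then the essential image consists of the vector bundles whose Harder--Narasimhan slopes lie in $[0,-C^2)$.
\end{mainthm}

This is modelled on Kahn's reduction to the exceptional curve \cite{Ka}. We replace the full sheaves used there by the largest extension having no quotient of negative slope along the core. The latter is a higher rank analogue of Bauer's maximal nef subdivisor \cite{Ba}. For an irreducible core, it is an optimal extension in the sense of Chen--Sun \cite{CS}.

Let $\Lambda=\kk\langle x,y\rangle$ be the free algebra, and let $\fd\Lambda$ be the category of finite dimensional left $\Lambda$-modules. The following is our main result.

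\begin{mainthm}[Theorem~\ref{wild}]\label{Thm C}
Assume that $R$ is not log canonical. There are $M\in\CM R$ and an exact sequence of $R$-$\Lambda$-bimodules
\[
0\longrightarrow M\otimes_\kk\Lambda\longrightarrow P\longrightarrow M\otimes_\kk\Lambda\longrightarrow0
\]
with the following property. The full subcategory $\mathscr C\subset\CM R$ of modules $P\otimes_\Lambda V$, $V\in\fd\Lambda$, has a radical ideal $\mathscr I$ such that $P\otimes_\Lambda-$ induces an equivalence
\[
\fd\Lambda\xrightarrow{\ \sim\ }\mathscr C/\mathscr I .
\]
\end{mainthm}

The proof has to overcome two difficulties. First, a morphism of $R$-modules usually acquires poles along the exceptional curves. We therefore pass to a root stack along the core, and construct bundles which are semistable of slope zero on every component. Morphisms between such bundles have no poles. They are algebraic substitutes for unitary representations of the local fundamental group, in the spirit of Mehta--Seshadri \cite{MS}. Second, taking global sections does not preserve flat families. We restore flatness by passing to extensions of a generic $\Lambda$-module on which a certain matrix pencil attains its noncommutative rank; compare \cite{IQS}.

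Section~\ref{sec: preliminaries} collects what we need on weighted curves and constructs the core and its root stacks. Section~\ref{sec: lc} treats log canonical singularities and proves Theorem~\ref{Thm B}. Section~\ref{sec: wild} proves Theorem~\ref{Thm C} and ends with examples.

\section{Weighted curves and surface singularities}\label{sec: preliminaries}

In this section, we fix the terminology, construct semistable bundles with prescribed fibres on weighted curves, and prove an extension property for morphisms. Throughout, $R$ is a normal surface singularity and $U=\Spec R\setminus\{\mm\}$. Restriction to $U$ is an equivalence
\[
\CM R\xrightarrow{\ \sim\ }\vect U,\qquad M\mapsto M_U,
\]
with quasi-inverse $H^0(U,-)$. A regular ring is log terminal and CM finite, so we assume that $R$ is not regular.

\subsection{Representation types}
For a smooth affine curve $B$, let $R_B$ be the $\mm$-adic completion of $R\otimes_\kk\kk[B]$. A \emph{family over $B$} is a finitely generated $R_B$-module, flat over $\kk[B]$, whose fibres at the closed points of $B$ belong to $\CM R$.

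\begin{definition}\label{def types}
We call $R$
\begin{itemize}
\item[(a)] \emph{CM finite} if $\CM R$ has finitely many indecomposable objects up to isomorphism;
\item[(b)] \emph{CM tame} if it is not CM finite and, for each $r$, the indecomposable objects of rank $r$ occur among the fibres of finitely many families over curves;
\item[(c)] \emph{CM wild} if there is a finitely generated $R$-$\Lambda$-bimodule $P$, flat over $\Lambda$, such that $P\otimes_\Lambda-$ sends $\fd\Lambda$ to $\CM R$, preserves indecomposability, and sends non-isomorphic modules to non-isomorphic modules.
\end{itemize}
\end{definition}

\begin{remark}\label{exclusive}
The three types exclude each other, by the usual dimension argument. If $R$ is CM wild, the one dimensional $\Lambda$-modules give pairwise non-isomorphic indecomposables $M_a$, $a\in\mathbb A^2$, of bounded rank. Since $R$ is an isolated singularity, there is an integer $s$ such that the modules $M_a/\mm^sM_a$ are still pairwise non-isomorphic; see \cite[Chapter~6]{Y}. Given a family $Q$ over a curve $B$, the pairs $(a,b)$ with $M_a/\mm^sM_a\simeq Q_b/\mm^sQ_b$ form a constructible set which maps injectively to $B$. It has dimension at most one, so finitely many such sets cannot project onto $\mathbb A^2$.
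\end{remark}

\subsection{Weighted projective curves}
A \emph{weighted projective curve} $\X$ is a smooth projective curve of genus $g$ with weights $p_x\ge2$ at finitely many points $x$, regarded as a root stack. At a weighted point $x$ there is a line bundle $\OO(\x)$ of degree $1/p_x$. The category $\coh\X$ is hereditary and has Serre duality with respect to a line bundle $\omega_\X$, where
\[
\deg\omega_\X=2g-2+\sum_x(1-1/p_x).
\]
We write $\mu=\deg/\rk$ for the slope, and $\mu_{\min}$, $\mu_{\max}$ for the extreme Harder--Narasimhan slopes.

The fibre of a vector bundle $A$ at a weighted point $x$ is a representation of the group scheme $\bmu_{p_x}$. For $j\in\Z/p_x$, let $a_{x,j}$ be the multiplicity in it of the fibre of $\OO(j\x)$. We say that $A$ is \emph{balanced at $x$} if $a_{x,j}$ does not depend on $j$, and \emph{balanced} if this holds at every weighted point.

For vector bundles $A$ and $B$, the Riemann--Roch formula reads
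\begin{equation}\label{RR}
\chi(A,B)=\rk A\,\rk B\,\bigl(\mu(B)-\mu(A)-\tfrac12\deg\omega_\X\bigr)+\sum_x\lambda_x(A,B),
\end{equation}
where $\chi=\dim\Hom-\dim\Ext^1$ and
\[
\lambda_x(A,B)=\sum_{i=0}^{p_x-1}\ \sum_{j\in\Z/p_x}\Bigl(\frac{p_x-1}{2p_x}-\frac{i}{p_x}\Bigr)a_{x,j}\,b_{x,j+i}.
\]
Indeed, the direct image of $A^\vee\otimes B$ on the underlying curve has degree $\deg(A^\vee\otimes B)-\sum_{x,i,j}(i/p_x)\,a_{x,j}b_{x,j+i}$. The bilinear form $\lambda_x$ vanishes if one of its arguments is balanced at $x$. Pairing $i$ with $p_x-i$ gives
\begin{equation}\label{lambda positive}
\lambda_x(A,A)=\frac12\Bigl(\sum_ja_{x,j}^2-\frac{(\rk A)^2}{p_x}\Bigr)\ge0.
\end{equation}

\begin{lemma}\label{balanced stable}
Assume $\deg\omega_\X>0$, and let $q\in\Q$. For every sufficiently divisible positive integer $r$, there is a balanced stable bundle $G$ of rank $r$ and slope $q$. It satisfies $\dim\Ext^1(G,G)=1+\frac12r^2\deg\omega_\X$.
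\end{lemma}

\begin{proof}
The direct sum of the line bundles $\OO(\sum_xi_x\x)$, $0\le i_x<p_x$, is balanced. Take a direct sum of copies of it. Twisting one line bundle summand at an ordinary point changes the degree by any prescribed integer. Hence, for $r$ sufficiently divisible, there is a balanced bundle of rank $r$ and slope $q$.

Since $\Ext^2$ vanishes, the stack of vector bundles on $\X$ is smooth. Our bundle therefore lies in a family $(G_t)_{t\in T}$ over a smooth irreducible variety whose Kodaira--Spencer maps are surjective. Every $G_t$ is balanced of rank $r$ and slope $q$. Let $Q$ be the relative Quot scheme of pairs $(t,A)$, where $A$ is a nonzero proper subbundle of $G_t$ with $\mu(A)\ge q$. Such an $A$ is determined by its direct image on the underlying curve, so $Q$ is of finite type by Grothendieck's lemma \cite[Lemma~1.7.9]{HL}.

Put $B=G_t/A$. As in \cite[Proposition~2.2.7]{HL}, there is an exact sequence
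\[
0\to\Hom(A,B)\to \mathrm T_{(t,A)}Q\to \mathrm T_tT\to\Ext^1(A,B).
\]
The last map is the Kodaira--Spencer map followed by $\Ext^1(G_t,G_t)\to\Ext^1(A,B)$, so it is surjective. Thus $\dim \mathrm T_{(t,A)}Q=\dim T+\chi(A,B)$. Since $G_t$ is balanced, we have $\lambda_x(A,B)=-\lambda_x(A,A)\le0$ by \eqref{lambda positive}. Since $\mu(B)\le\mu(A)$, formula \eqref{RR} gives $\chi(A,B)<0$. Hence $\dim Q<\dim T$, and a general $G_t$ is stable. The last assertion follows from \eqref{RR}.
\end{proof}

We also need two weight types with $\deg\omega_\X<0$.

\begin{lemma}\label{balanced explicit}
Let $N\ge3$ be odd, and let $\X$ be a weighted projective line of type $(N,N)$ or $(2,2,N)$. For each $q\in\frac1N\Z$, there is a semistable bundle of rank $N$ and slope $q$ which is balanced at the points of weight $N$.
\end{lemma}

\begin{proof}
After twisting, we may assume $q=0$. For type $(N,N)$, take $\bigoplus_{j=0}^{N-1}\OO(j\x_1-j\x_2)$.

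For type $(2,2,N)$, we have $\omega_\X=\OO(\x_1-\x_2-\x_3)$. Put $A_j=\OO(\x_1-\x_2-j\x_3)$. For $1\le i\le j\le(N-1)/2$, the space $\Ext^1(\OO(i\x_3),A_j)$ is dual to $H^0(\OO((i+j-1)\x_3))\simeq\kk$. Hence the inclusion $\OO(i\x_3)\to\OO(j\x_3)$ induces an isomorphism on $\Ext^1(-,A_j)$. Take a nonsplit sequence
\[
0\to A_j\to F_j\to\OO(j\x_3)\to0.
\]
Then $F_j$ has slope zero. A line subbundle of positive degree embeds into $\OO(j\x_3)$ with cokernel of degree less than $1/2$. It is therefore $\OO(i\x_3)$ for some $1\le i\le j$. This is impossible, since the sequence does not split over $\OO(i\x_3)$. So $F_j$ is semistable. Its characters at $x_3$ are $j$ and $-j$, and $\OO\oplus\bigoplus_jF_j$ is the required bundle.
\end{proof}

\subsection{The core of a resolution}\label{sec: core}
Take a resolution of $\Spec R$ whose exceptional divisor has simple normal crossings, and which is minimal with this property \cite{L2}. We define log discrepancies by the numerical pullback of the canonical divisor. Then $R$ is \emph{log terminal} (resp.\ \emph{log canonical}) if all exceptional curves have positive (resp.\ nonnegative) log discrepancy. We refer to \cite[Sections~2.2 and~3.3]{Ko} for these notions in arbitrary characteristic.

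The \emph{valence} of an exceptional curve is the number of points in which it meets the others. A \emph{branch curve} is an exceptional curve of positive genus or of valence at least three. If there is none, the exceptional divisor is a cycle or a chain of rational curves. In the case of a chain, we declare one of its curves to be a branch curve. A \emph{leg} is a connected component of the union of the non-branch curves which contains a curve of valence one. Thus a leg is a chain of rational curves, attached at one end to a branch curve. By minimality, its curves have self-intersection at most $-2$.

Contracting the legs gives a normal scheme $Y$, projective over $R$ \cite[Theorem~27.1]{L1}. Let $E=\sum_vC_v$ be its reduced exceptional divisor. At the image of a leg, the completed local ring of $Y$ is $\kk[[u,w]]^{\bmu_m}$ for some $m\ge2$. Here $\bmu_m$ acts on $u$ and $w$ with weights prime to $m$, and $E$ is the image of $u=0$; see \cite[Section~3.3]{Ko} and \cite[Section~2]{LN}. We call $m$ the \emph{order} of the leg. Away from these points, $Y$ is regular and $E$ has simple normal crossings.

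The matrix $(C_v\cdot C_w)$ is negative definite and $E$ is connected. Hence
\begin{equation}\label{negativity}
\text{all entries of }(C_v\cdot C_w)^{-1}\text{ are negative.}
\end{equation}
Let $g_v$ be the genus of $C_v$, and let $t_v$ be the number of points in which $C_v$ meets the other components of $E$. Adjunction gives
\[
\kappa_v:=(K_Y+E)\cdot C_v=2g_v-2+t_v+\sum(1-1/m),
\]
where $m$ runs over the orders of the legs attached to $C_v$.

\begin{proposition}\label{three cases}
Exactly one of the following holds.
\begin{itemize}
\item[(i)] $E$ is irreducible and $\kappa_v<0$. In this case $R$ is log terminal.
\item[(ii)] All $\kappa_v$ vanish. In this case $R$ is log canonical but not log terminal.
\item[(iii)] All $\kappa_v$ are nonnegative and one is positive. In this case $R$ is not log canonical.
\end{itemize}
Moreover, if $E$ is reducible and $\kappa_v=0$, then $C_v$ is rational, $C_v^2\in\Z$, and either $t_v=2$ and $C_v$ has no legs, or $t_v=1$ and $C_v$ has exactly two legs, both of order two.
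\end{proposition}

\begin{proof}
Suppose that $E$ is reducible. If $t_v\ge2$, then $\kappa_v\ge0$. If $t_v=1$, then $C_v$ is a branch curve, since otherwise it would lie in a leg. So it has positive genus or at least two legs, and again $\kappa_v\ge0$. This gives the three cases, and the description of the components with $\kappa_v=0$. A leg of order two is a single $(-2)$-curve and contributes $1/2$ to $C_v^2$, so $C_v^2\in\Z$ for these components.

The log discrepancies $a_v$ of the curves $C_v$ satisfy $\sum_wa_wC_w\cdot C_v=\kappa_v$. By \eqref{negativity}, they are positive, zero and negative in cases (i), (ii) and (iii), respectively. The curves in the legs have positive log discrepancy for the pair $(Y,E)$. In cases (i) and (ii), they therefore have positive log discrepancy for $R$.
\end{proof}

\subsection{Root stacks along the core}\label{sec: root stacks}
For an integer $N\ge1$, consider the stack
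\[
\cY=\cY_N=\Bigl[\Spec_Y\Bigl(\bigoplus_{(d_v)}\OO_Y\bigl(\textstyle\sum_v\lfloor d_v/N\rfloor C_v\bigr)\Bigr)\Big/\prod_v\mathbb G_m\Bigr],
\]
where $(d_v)$ runs over all tuples of integers. Thus $\cY_1$ is obtained from $Y$ by replacing each singular point by $[\Spec\kk[[u,w]]/\bmu_m]$, and $\cY_N$ is the $N$-th root stack of $\cY_1$ along each component of $E$. The stack $\cY$ is regular of dimension two, so reflexive sheaves on it are locally free. It carries Cartier divisors $\cC_v$ such that $N\cC_v$ is the pullback of $C_v$. Put $\cE=\sum_v\cC_v$. The complement of $\cE$ is $U$, and we write $\iota\colon U\to\cY$ for the inclusion. For $N=1$, the curve $\cE$ is the \emph{core} of $R$.

The stabilizers of $\cY$ are diagonalizable, and all their characters occur in finitely many line bundles $\OO(\sum_vd_v\cC_v)$. Hence $\coh\cY$ is equivalent to the category of coherent modules over a coherent sheaf of algebras on $Y$, in any characteristic. In particular, Grothendieck's existence theorem holds for $\cY$. For each $\cF\in\coh\cY$, the space $H^1(\cY,\cF)$ is finite dimensional and $H^2(\cY,\cF)=0$.

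Let $\X_v$ be the curve $C_v$ with weight $m$ at each leg of order $m$, and with weight $N$ at each of its $t_v$ crossing points. Then
\begin{equation}\label{degree omega}
\deg\omega_{\X_v}=\kappa_v-t_v/N,
\end{equation}
and $\cC_v$ is a $\bmu_N$-gerbe over $\X_v$. Put $L_v=\OO(\cC_v)|_{\cC_v}$. The characters of $\bmu_N$ decompose $\coh\cC_v$ into a product of $N$ copies of $\coh\X_v$. Explicitly, each sheaf is uniquely of the form $\bigoplus_{i=0}^{N-1}G_i\otimes L_v^i$ with $G_i\in\coh\X_v$, and we call $G_i$ its \emph{$i$-th block}. We extend degrees and slopes to $\cC_v$ by setting $\deg L_v=C_v^2/N$. Then
\begin{equation}\label{degree divisor}
\deg\OO\bigl(\textstyle\sum_wd_w\cC_w\bigr)\big|_{\cC_v}=\frac1N\sum_wd_w\,C_w\cdot C_v.
\end{equation}

\begin{lemma}\label{basic}
Let $\cM,\cN\in\vect\cY$. The following hold.
\begin{itemize}
\item[(a)] Every vector bundle on $\cE$ lifts to a vector bundle on $\cY$, and the restriction $\Ext^1_\cY(\cM,\cN)\to\Ext^1_\cE(\cM|_\cE,\cN|_\cE)$ is surjective.
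\item[(b)] A morphism $\cM\to\cN$ which is invertible on $\cE$ is invertible.
\item[(c)] If $\mu_{\min}(\cM|_{\cC_v})\ge0\ge\mu_{\max}(\cN|_{\cC_v})$ for all $v$, then every morphism $\cM|_U\to\cN|_U$ extends uniquely to $\cY$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The obstructions to lifting a bundle to the successive thickenings of $\cE$ lie in $H^2$ and vanish. The existence theorem then gives a bundle on $\cY$. The second assertion also follows from the vanishing of $H^2$.

(b) The locus where the morphism is not invertible is closed. Since $Y$ is proper over the local ring $R$, this locus is empty if it does not meet $\cE$.

(c) Let $\varphi$ be a nonzero morphism over $U$. There is a unique divisor $D=\sum_vd_v\cC_v$ such that $\varphi$ extends to a morphism $\cM\to\cN(D)$ whose restriction to each $\cC_v$ is nonzero. Comparing slopes gives $\deg\OO(D)|_{\cC_v}\ge0$ for all $v$. By \eqref{degree divisor} and \eqref{negativity}, all $d_v$ are nonpositive.
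\end{proof}

Let $\mathscr A\subset\vect\cE$ be the full subcategory of bundles whose restriction to each $\cC_v$ is semistable of slope zero. Let $\widetilde{\mathscr A}\subset\vect\cY$ consist of the bundles whose restriction to $\cE$ lies in $\mathscr A$. Both subcategories are closed under extensions.

\begin{proposition}\label{semistable category}
The following hold.
\begin{itemize}
\item[(a)] $\mathscr A$ is an abelian length category, and restriction to each $\cC_v$ is exact on it.
\item[(b)] The functor $H^0(\cY,-)\colon\widetilde{\mathscr A}\to\CM R$ is well defined and fully faithful.
\end{itemize}
\end{proposition}

\begin{proof}
(a) A morphism of semistable bundles of slope zero on $\cC_v$ has kernel and cokernel of the same kind. So a morphism in $\mathscr A$ has constant rank on the fibres of the connected reduced curve $\cE$. Its kernel, image and cokernel are therefore vector bundles, and their formation commutes with restriction to $\cC_v$. The length of an object is bounded by its rank.

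(b) By Lemma~\ref{basic}(c), restriction to $U$ is fully faithful on $\widetilde{\mathscr A}$. Since $\OO_\cY\in\widetilde{\mathscr A}$, we also have $H^0(\cY,-)=H^0(U,-)$ on $\widetilde{\mathscr A}$.
\end{proof}

\section{Ideal quotients for log canonical singularities}\label{sec: lc}

In this section, we take $N=1$, so that $\cC_v=\X_v$. We attach to each $M\in\CM R$ a vector bundle on $\cY$, functorially in $M$. For log canonical $R$, we show that its restriction to the core determines $M$.

\subsection{The largest nonnegative extension}

\begin{definition}
A sheaf $\cF\in\coh\cY$ is \emph{nonnegative} if $\Hom(\cF,Q)=0$ for every $v$ and every semistable bundle $Q$ of negative slope on $\cC_v$.
\end{definition}

A vector bundle $\cF$ is nonnegative if and only if $\mu_{\min}(\cF|_{\cC_v})\ge0$ for all $v$. Nonnegative sheaves are closed under quotients and extensions. They include the sheaves of finite support, and the semistable bundles of nonnegative slope on each $\cC_v$. It follows that the reflexive hull of a torsion-free nonnegative sheaf is nonnegative.

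An \emph{extension} of $M\in\CM R$ is a locally free subsheaf of $\iota_*M_U$ whose restriction to $U$ is $M_U$.

\begin{proposition}\label{largest extension}
Let $M\in\CM R$. Then $\iota_*M_U$ has a largest nonnegative coherent subsheaf $M^+$. It is an extension of $M$, it is functorial in $M$, and the following hold.
\begin{itemize}
\item[(a)] $\Hom(\cF,\iota_*M_U/M^+)=0$ for every nonnegative $\cF\in\coh\cY$.
\item[(b)] The Harder--Narasimhan slopes of $M^+|_{\cC_v}$ lie in $[0,-C_v^2)$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\cM$ be any extension of $M$, for instance the reflexive hull of its pullback. By \eqref{negativity}, there is an effective divisor $Z$ supported on $\cE$ which has negative degree on every component. For $j\gg0$, the extension $\cM(-jZ)$ is nonnegative, and $\mu_{\max}(\cM(jZ)|_{\cC_v})\le0$ for all $v$. Fix such a $j$.

Let $\cF\subset\iota_*M_U$ be coherent and nonnegative. The reflexive hull of $\cF+\cM(-jZ)$ is a nonnegative extension of $M$. By Lemma~\ref{basic}(c), it is contained in $\cM(jZ)$. Hence the sum $M^+$ of all such $\cF$ is a finite sum. It is nonnegative, contains $\cM(-jZ)$, and equals its reflexive hull. Functoriality holds because images of nonnegative sheaves are nonnegative.

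(a) Write the image of a morphism from $\cF$ as $\cF'/M^+$. Then $\cF'$ is coherent and nonnegative, so $\cF'=M^+$.

(b) The lower bound is nonnegativity. The bundle $M^+(\cC_v)|_{\cC_v}$ is a subsheaf of $\iota_*M_U/M^+$. By (a), it has no nonzero semistable subbundle of nonnegative slope. This is the upper bound.
\end{proof}

\subsection{The ideal quotient}

\begin{lemma}\label{lifting morphisms}
Assume that $R$ is log canonical. Let $M\in\CM R$, and let $\cN\in\vect\cY$ be nonnegative. Then every morphism $M^+|_\cE\to\cN|_\cE$ lifts to a morphism $M^+\to\cN$.
\end{lemma}

\begin{proof}
It suffices to show $H^1(\cY,\cF)=0$ for $\cF=\sHom(M^+,\cN)(-\cE)$. The morphism $\cY\to Y$ is an isomorphism in codimension one. Its direct image is exact and identifies vector bundles on $\cY$ with reflexive sheaves on $Y$. Let $\omega_\cY$ be the line bundle corresponding to $\omega_Y$. Reflexive sheaves on $Y$ are Cohen--Macaulay, so formal duality on $Y$ \cite{L2} shows that $H^1(\cY,\cF)$ is dual to $H^1_\cE(\cY,\cF^\vee\otimes\omega_\cY)$.

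Put $\mathcal L=\omega_\cY(\cE)$. Since $\cE$ is a Cartier divisor, we have
\[
H^1_\cE(\cY,\cF^\vee\otimes\omega_\cY)=\Hom(\cN\otimes\mathcal L^{-1},\,\iota_*M_U/M^+).
\]
By Proposition~\ref{three cases}, $\deg\mathcal L|_{\cC_v}=\kappa_v\le0$ for all $v$. Hence $\cN\otimes\mathcal L^{-1}$ is nonnegative, and the right-hand side vanishes by Proposition~\ref{largest extension}(a).
\end{proof}

Let $\mathscr I$ be the ideal of $\CM R$ consisting of the morphisms $f$ with $f^+|_\cE=0$.

\begin{theorem}\label{ideal quotient}
Assume that $R$ is log canonical. Then $\mathscr I$ is a radical ideal, and $M\mapsto M^+|_\cE$ induces a fully faithful functor
\[
\CM R/\mathscr I\longrightarrow\vect\cE.
\]
In particular, $M^+|_\cE$ determines $M$, and it is indecomposable if and only if $M$ is. If $E=C$ is irreducible, then the essential image consists of the bundles whose Harder--Narasimhan slopes lie in $[0,-C^2)$.
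\end{theorem}

\begin{proof}
The functor is full by Lemma~\ref{lifting morphisms}, and $\mathscr I$ is radical by Lemma~\ref{basic}(b). The second assertion follows, since both categories are Krull--Schmidt.

Let $E=C$ be irreducible. One inclusion is Proposition~\ref{largest extension}(b). Conversely, let $G$ have its slopes in $[0,-C^2)$. Choose a lift $\cG$ to $\cY$, and put $M=H^0(U,\cG)$. Then $\cG\subset M^+$. The sheaf $\iota_*M_U/\cG$ has an exhaustive filtration with factors $G\otimes\OO(j\cE)$, $j\ge1$, all of whose slopes are negative. So the morphism $M^+\to\iota_*M_U/\cG$ vanishes, and $M^+=\cG$.
\end{proof}

\subsection{Finite and tame type}
We recall the known classification of vector bundles on the curves which occur as cores of log canonical singularities.

\begin{proposition}\label{known bundles}
Consider the indecomposable vector bundles on $\cE$ whose Harder--Narasimhan slopes on all components lie in a fixed bounded interval.
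\begin{itemize}
\item[(a)] In case \textup{(i)} of Proposition~\ref{three cases}, there are finitely many up to isomorphism.
\item[(b)] In case \textup{(ii)}, those of a given rank occur among the fibres of finitely many vector bundles on products $\cE\times B$, where $B$ is a smooth affine curve.
\end{itemize}
\end{proposition}

\begin{proof}
In case (i), $\cE$ is a domestic weighted projective line, and (a) is contained in \cite[Section~5]{GL}. In case (ii), an irreducible $\cE$ is an elliptic curve or a tubular weighted projective line. For these, (b) holds by \cite{At} and \cite{LM,Ri}, respectively.

By Proposition~\ref{three cases}, a reducible $\cE$ is either a cycle of projective lines, or a chain of projective lines whose two end components have weight type $(2,2)$. These are treated in \cite{DG} and \cite{DV}; we recall the reduction. A bundle splits into line bundles on each component, and our bounds leave finitely many splitting types. The remaining data are the gluing matrices at the nodes. A morphism from a line bundle to one of larger degree can take arbitrary values at the nodes of the component. In each degree there is one line bundle on an unweighted component, and there are two orthogonal ones on an end component. Hence the gluing matrices form a representation of a bunch of semichains. The indecomposable representations of a given dimension lie in finitely many one-parameter families \cite{Bo,CB1}.
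\end{proof}

\begin{theorem}\label{finite and tame}
If $R$ is log terminal, then it is CM finite. If $R$ is log canonical but not log terminal, then it is CM tame.
\end{theorem}

\begin{proof}
The first assertion follows from Theorem~\ref{ideal quotient} and Propositions~\ref{largest extension}(b) and~\ref{known bundles}(a). Assume now that all $\kappa_v$ vanish. We proceed in two steps.

\emph{Step $1$}: We show that $R$ is not CM finite. Let $\omega_\cE$ be the pullback of the dualizing sheaf $\omega_E$, twisted by $(p_x-1)\x$ at each weighted point $x$. It has degree $\kappa_v=0$ on each component, and $H^1(\cE,\omega_\cE)=H^1(E,\omega_E)\ne0$. For nonzero $G\in\mathscr A$, the trace $\sEnd(G)\otimes\omega_\cE\to\omega_\cE$ is surjective, so $\Ext^1(G,G\otimes\omega_\cE)\ne0$. Thus $G$ has a nonsplit extension by a simple object of $\mathscr A$. If $G$ has simple top, then so does this extension. Hence $\mathscr A$ has indecomposable objects of unbounded rank. Their lifts to $\cY$ are indecomposable, and Proposition~\ref{semistable category}(b) gives indecomposable modules of unbounded rank.

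\emph{Step $2$}: We lift the families of Proposition~\ref{known bundles}(b). As in Lemma~\ref{basic}(a), a vector bundle on $\cE\times B$ lifts to a vector bundle $\cP$ on $\cY\times_R\Spec R_B$. Choose a Noether normalization $\kk[[s,t]]\subset R$. Then $R_B$ is finite and free over the regular ring $T=\kk[B][[s,t]]$ of dimension three.

Let $Q$ be the double $T$-dual of $H^0(\cP)$. It is a finitely generated $R_B$-module which agrees with $\cP$ outside $V(s,t)$. A reflexive $T$-module is locally free outside finitely many closed points, and these lie in $V(s,t)=B$. After removing them from $B$ and completing again, $Q$ is projective over $T$. So $Q$ is a family over $B$, with fibres $Q_b=H^0(U,\cP_b)$.

Let $M\in\CM R$ satisfy $M^+|_\cE\simeq\cP_b|_\cE$. Then $\cP_b$ is nonnegative, and Lemmas~\ref{lifting morphisms} and~\ref{basic}(b) give $M^+\simeq\cP_b$. Hence $M\simeq Q_b$, unless $b$ is one of the removed points. By Theorem~\ref{ideal quotient} and Proposition~\ref{largest extension}(b), finitely many such families contain all but finitely many indecomposables of a given rank. The others lie in constant families.
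\end{proof}

The numerical part of the McKay correspondence thus holds in every characteristic.

\begin{corollary}
Let $R$ be log terminal, and let $\Gamma\subset\mathrm{GL}_2(\mathbb C)$ be a small finite subgroup such that $\mathbb C^2/\Gamma$ has the same weighted resolution graph. The indecomposable objects of rank $r$ in $\CM R$ are in bijection with the irreducible complex representations of $\Gamma$ of dimension $r$.
\end{corollary}

\begin{proof}
The weights of the core and the number $C^2$ depend only on the graph. The indecomposable bundles on a domestic weighted projective line are semistable, and correspond bijectively to the real roots of positive rank \cite{GL,CB2}. By Theorem~\ref{ideal quotient}, the number of indecomposables of rank $r$ depends only on the graph. For $\mathbb C[[u,w]]^\Gamma$, the assertion holds by \cite{He,Au}.
\end{proof}

\section{Singularities which are not log canonical}\label{sec: wild}

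In this section, we assume that $R$ is not log canonical. We first construct an object of $\mathscr A$ with only scalar endomorphisms and many self-extensions. We then turn it into a flat family of $R$-modules.

By Proposition~\ref{three cases}, all $\kappa_v$ are nonnegative, and $\kappa_{v_0}>0$ for some $v_0$. Fix an odd integer $N\ge3$ such that $\kappa_v>t_v/N$ whenever $\kappa_v>0$. From now on, $\cY$, $\cE$ and $\mathscr A$ refer to this $N$.

\subsection{A bundle with many self-extensions}

\begin{proposition}\label{brick}
There is $G\in\mathscr A$ with $\End(G)=\kk$ and $\dim\Ext^1_\cE(G,G)\ge3$.
\end{proposition}

\begin{proof}
Let $r$ be sufficiently divisible. For each $v$ and $0\le i<N$, we choose a semistable bundle $G_{v,i}$ on $\X_v$ of rank $rN$ and slope $-iC_v^2/N$ which is balanced at the crossing points.
\begin{itemize}
\item If $\kappa_v>0$, then $\deg\omega_{\X_v}>0$ by \eqref{degree omega}, and we use Lemma~\ref{balanced stable}.
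\item If $\kappa_v=0$, then $E$ is reducible. By Proposition~\ref{three cases}, $\X_v$ has type $(N,N)$ or $(2,2,N)$, and $C_v^2\in\Z$. We take $r$ copies of the bundle in Lemma~\ref{balanced explicit}.
\end{itemize}
For $r$ large, the bundle $S:=G_{v_0,0}$ is stable with $\dim\Ext^1(S,S)\ge3$.

The bundle $G_v=\bigoplus_iG_{v,i}\otimes L_v^i$ on $\cC_v$ is semistable of slope zero. At a crossing of $\cC_v$ and $\cC_w$, the stack $\cE$ has the form
\[
\bigl[\Spec\kk[[u_v,u_w]]/(u_vu_w)\big/\bmu_N\times\bmu_N\bigr].
\]
On the fibre of $G_{v,i}\otimes L_v^i$, the first factor acts by the character of $L_v^i$, and the second acts by $r$ copies of its regular representation. Hence the fibre of $G_v$ consists of $r$ copies of the regular representation of $\bmu_N\times\bmu_N$. The same holds for $G_w$. Choosing isomorphisms between these fibres at all crossings, we glue the $G_v$ to an object of $\mathscr A$ whose $0$-th block on $\cC_{v_0}$ is $S$.

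Among the objects of $\mathscr A$ with this last property, let $G$ have minimal rank. Suppose that $f$ is a nonzero noninvertible endomorphism of $G$. By Proposition~\ref{semistable category}(a), its kernel and image lie in $\mathscr A$ and have smaller rank. Since $S$ is stable, one of them has $S$ as its $0$-th block on $\cC_{v_0}$, a contradiction. Hence $\End(G)=\kk$.

Finally, $H^1$ is right exact on $\cE$. So $\Ext^1_\cE(G,G)$ surjects onto $H^1(\cC_{v_0},\sEnd(G)|_{\cC_{v_0}})$, which has $\Ext^1(S,S)$ as a direct summand.
\end{proof}

\subsection{Families of extensions}
We use the following standard construction twice. Let $A$ be an object of a $\kk$-linear abelian category, and let $e=(e_0,e_1,e_2)$ be a triple of classes in $\Ext^1(A,A)$. Represent it by an exact sequence
\[
0\to A^3\to K\to A\to0.
\]
For $V\in\fd\Lambda$, tensor this sequence with $V$ over $\kk$, and form the pushout along $(1,x,y)\colon A^3\otimes V\to A\otimes V$. We obtain an exact sequence
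\begin{equation}\label{A_e}
0\to A\otimes V\to A_e(V)\to A\otimes V\to0
\end{equation}
with class $e_0\otimes1+e_1\otimes x+e_2\otimes y$. The functor $V\mapsto A_e(V)$ is exact and $\kk$-linear.

\begin{lemma}\label{retraction}
Assume that $\End(A)=\kk$ and that $e_0,e_1,e_2$ are linearly independent. Then each morphism $\varphi\colon A_e(V)\to A_e(V')$ is compatible with the sequences \eqref{A_e}, and induces $1\otimes\alpha$ on both end terms for a unique $\alpha\in\Hom_\Lambda(V,V')$. The assignment $\varphi\mapsto\alpha$ is linear, respects composition and sends $A_e(\alpha)$ to $\alpha$. If $\alpha$ is invertible, then so is $\varphi$.
\end{lemma}

\begin{proof}
The connecting map $V'=\Hom(A,A\otimes V')\to\Ext^1(A,A)\otimes V'$ is injective, since its $e_0$-component is the identity. So every morphism $A\to A_e(V')$ factors through the subobject $A\otimes V'$. Hence $\varphi$ induces morphisms $1\otimes\alpha$ on the subobjects and $1\otimes\beta$ on the quotients. Comparing extension classes gives
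\[
e_0\otimes\alpha+e_1\otimes\alpha x+e_2\otimes\alpha y=e_0\otimes\beta+e_1\otimes x\beta+e_2\otimes y\beta.
\]
Thus $\alpha=\beta$, and this map is $\Lambda$-linear. The last assertion is the five lemma.
\end{proof}

Let $G$ be as in Proposition~\ref{brick}. By Lemma~\ref{basic}(a), we can choose a lift $\cG\in\widetilde{\mathscr A}$ and classes $e_0,e_1,e_2\in\Ext^1_\cY(\cG,\cG)$ whose restrictions to $\cE$ are linearly independent. Each $\cG_e(V)$ lies in $\widetilde{\mathscr A}$, so we have a functor
\[
\Phi\colon\fd\Lambda\longrightarrow\CM R,\qquad\Phi(V)=H^0(\cY,\cG_e(V)).
\]
This functor need not be exact, and therefore need not come from a flat bimodule. The next proposition removes this defect. For $W\in\fd\Lambda$, let $\Filt W$ denote the category of iterated extensions of copies of $W$.

\begin{proposition}\label{exactness}
There is a simple module $W\in\fd\Lambda$ with $\dim\Ext^1_\Lambda(W,W)\ge3$ such that $\Phi$ is exact on $\Filt W$.
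\end{proposition}

\begin{proof}
Put $h(V)=\dim H^1(\cY,\cG_e(V))$ and $c=\dim H^1(\cY,\cG)$. We proceed in two steps.

\emph{Step $1$}: We show that $h(V)/\dim V$ attains its infimum at a simple module of dimension at least two. Let $\delta_i\colon H^0(\cY,\cG)\to H^1(\cY,\cG)$ be the connecting map of $e_i$. The connecting map of \eqref{A_e} is
\[
\delta_V=\delta_0\otimes1+\delta_1\otimes x+\delta_2\otimes y.
\]
Since $H^2$ vanishes, we have $h(V)=2c\dim V-\rk\delta_V$. The common kernel of the $\delta_i$ has finite codimension, so we may regard them as finite matrices.

Let $\rho(n)$ be the largest value of $\rk\delta_V$ on modules of dimension $n$. It is attained on a dense open set of pairs of $n\times n$ matrices. It equals the rank, over the field $F$ of rational functions in $2n^2$ variables, obtained by substituting generic matrices for $x$ and $y$. By Amitsur's theorem \cite[Section~3.2]{Ro}, these generic matrices lie in a division subalgebra of $M_n(F)$. Row and column operations over this division algebra show that $n$ divides $\rho(n)$. This is the argument behind the regularity lemma of \cite{IQS}.

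Thus $\rho(n)/n\in\{0,1,\dots,c\}$, and the maximum is attained at some $n$. Since $\rho(2n)\ge2\rho(n)$, we may assume $n\ge2$. The simple modules form a nonempty open set of pairs of $n\times n$ matrices. Hence there is a simple module $W$ of dimension $n$ with $\rk\delta_W=\rho(n)$. The Euler form of $\Lambda$ gives $\dim\Ext^1_\Lambda(W,W)=n^2+1\ge3$.

\emph{Step $2$}: We show that $\Phi$ is exact on $\Filt W$. Let $V\in\Filt W$ have length $\ell$. The long exact cohomology sequence gives $h(V)\le\ell\,h(W)$, and Step~1 gives the reverse inequality. So $h$ is additive on each exact sequence $0\to V'\to V\to V''\to0$ in $\Filt W$. In the exact sequence
\[
\Phi(V)\to\Phi(V'')\to H^1(\cG_e(V'))\to H^1(\cG_e(V))\to H^1(\cG_e(V''))\to0,
\]
the second map therefore vanishes.
\end{proof}

\subsection{Wildness}

\begin{theorem}\label{wild}
Assume that $R$ is not log canonical. There are $M\in\CM R$ and an exact sequence of $R$-$\Lambda$-bimodules
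\[
0\to M\otimes_\kk\Lambda\to P\to M\otimes_\kk\Lambda\to0
\]
such that $P\otimes_\Lambda-$ induces an equivalence $\fd\Lambda\simeq\mathscr C/\mathscr I$. Here $\mathscr C\subset\CM R$ is the full subcategory of modules $P\otimes_\Lambda V$, and $\mathscr I$ is a radical ideal of $\mathscr C$. In particular, $R$ is CM wild.
\end{theorem}

\begin{proof}
Let $W$ be as in Proposition~\ref{exactness}. Choose a linearly independent triple $\eta$ in $\Ext^1_\Lambda(W,W)$, represented by $0\to W^3\to K\to W\to0$. Put $M=\Phi(W)$.

\emph{Step $1$}: We construct $P$. Since $\Phi$ is exact on $\Filt W$, we have an exact sequence $0\to M^3\to\Phi(K)\to M\to0$ in $\CM R$. Tensor it with $\Lambda$ over $\kk$, and let $P$ be the pushout along
\[
(1,x,y)\colon M^3\otimes\Lambda\to M\otimes\Lambda,
\]
where $x$ and $y$ act by left multiplication. This gives the required sequence of bimodules. In particular, $P$ is finitely generated as a bimodule and free as a right $\Lambda$-module.

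For $V\in\fd\Lambda$, the pushout defining $W_\eta(V)$ is an exact sequence
\[
0\to W^3\otimes V\to(K\otimes V)\oplus(W\otimes V)\to W_\eta(V)\to0
\]
in $\Filt W$. Applying $\Phi$ yields a natural isomorphism
\[
P\otimes_\Lambda V\simeq\Phi(W_\eta(V)).
\]

\emph{Step $2$}: We construct a left inverse of $P\otimes_\Lambda-$. Write $\cM_V=\cG_e(W_\eta(V))$. For $V,V'\in\fd\Lambda$, consider the maps
\begin{align*}
\Hom_R(P\otimes_\Lambda V,P\otimes_\Lambda V')&\xrightarrow{\ \sim\ }\Hom_\cY(\cM_V,\cM_{V'})\\
&\longrightarrow\Hom_\cE(\cM_V|_\cE,\cM_{V'}|_\cE)\\
&\longrightarrow\Hom_\Lambda(W_\eta(V),W_\eta(V'))\\
&\longrightarrow\Hom_\Lambda(V,V').
\end{align*}
The first is given by Proposition~\ref{semistable category}(b), and the second is restriction. We have $\cM_V|_\cE=G_{e|_\cE}(W_\eta(V))$, so Lemma~\ref{retraction} for $G$ gives the third map. The same lemma for $W$ gives the fourth.

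All four maps are linear and respect composition. They define a functor $\Psi\colon\mathscr C\to\fd\Lambda$ with $\Psi(P\otimes\alpha)=\alpha$ for every morphism $\alpha$. Let $\mathscr I$ be its kernel. Then $\Psi$ and $P\otimes_\Lambda-$ induce mutually inverse equivalences between $\mathscr C/\mathscr I$ and $\fd\Lambda$. By Lemmas~\ref{retraction} and~\ref{basic}(b), a morphism $f$ is invertible whenever $\Psi(f)$ is. Hence $\mathscr I$ is radical.

If $P\otimes_\Lambda V\simeq P\otimes_\Lambda V'$, then applying $\Psi$ gives $V\simeq V'$. If $V$ is indecomposable and $f$ is an idempotent endomorphism of $P\otimes_\Lambda V$, then $\Psi(f)=1$ or $\Psi(1-f)=1$. So $f$ or $1-f$ is invertible, and $P\otimes_\Lambda V$ is indecomposable.
\end{proof}

Together with Theorem~\ref{finite and tame} and Remark~\ref{exclusive}, this proves Theorem~\ref{Thm A}.

\begin{remark}
Let $R'$ be a reduced complete Cohen--Macaulay surface singularity, and let $R$ be the normalization of one of its irreducible components. Restriction of scalars $\CM R\to\CM R'$ is fully faithful. Hence $R'$ is CM wild as soon as $R$ is not log canonical.
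\end{remark}

We finish with two families of rational singularities. In both, the characteristic is arbitrary and all exceptional curves are rational.

\begin{example}
Let the resolution consist of a $(-b)$-curve, $b\ge3$, meeting four disjoint $(-2)$-curves. The core is a weighted projective line $\X$ of type $(2,2,2,2)$, and $C^2=2-b$. Indecomposable bundles on $\X$ are semistable \cite{GL}. By Theorem~\ref{ideal quotient}, the indecomposable objects of $\CM R$ correspond bijectively to the indecomposable bundles on $\X$ with slope in $[0,b-2)$. If one of the four curves is replaced by a $(-3)$-curve, then $\kappa=1/6$, and $R$ is CM wild.
\end{example}

\begin{example}
Let the resolution have the dual graph
\[
\begin{array}{ccccccc}
 & & -2 & & -2 & & \\
 & & | & & | & & \\
-b & \text{---} & -3 & \text{---} & -3 & \text{---} & -2
\end{array}
\]
with $b\ge2$. This is a rational singularity of multiplicity $b+2$, so it is not Gorenstein. Its graph is not star-shaped, so it is not the completion of a positively graded ring. The core has two components, with
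\[
\kappa_1=\frac12-\frac1b\quad\text{and}\quad\kappa_2=0.
\]
For $b=2$, the ring $R$ is CM tame. For $b\ge3$, it is CM wild, and one can take $N=7$ in Proposition~\ref{brick}. The bundles used there are glued from stable bundles on the weighted projective line of type $(2,b,7)$ and from the explicit bundles of Lemma~\ref{balanced explicit} on the line of type $(2,2,7)$.
\end{example}

\end{document}
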